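# Conformal dimension and vanishing theorems for the $\ell^2$–homology of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract** Let $G$ be a word hyperbolic group whose boundary has conformal dimension $Q$. We show that the $\ell^p$–cohomology of $G$ vanishes in degree $j\ge 2$ whenever $p>Q/(j-1)$. In particular, $b^{(2)}_j(G)\ne0$ forces $Q\ge 2(j-1)$.

Now let $G$ be the fundamental group of a closed aspherical manifold $M$ of dimension $n=2k$, and suppose $Q<n$. We deduce that $M$ satisfies Singer's Conjecture, with a spectral gap, and that $(-1)^k\chi(M)>|\sigma(M)|$.

We also obtain Singer's Conjecture for locally CAT$(-1)$ manifolds of even dimension $n$ and entropy at most $n$. Finally, we prove the action dimension conjecture of Davis and Okun for convex cocompact groups acting on any symmetric space of rank one.

## 0 Introduction

The following three conjectures are discussed by Davis and Okun in [DO]. The second implies the first, by Atiyah's formula $\chi=\sum(-1)^jb_j^{(2)}$. The third implies the second, by Poincaré duality.

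**The Euler Characteristic Conjecture 0.1** *Every closed aspherical $2k$–manifold satisfies $(-1)^k\chi\ge0$.*

**Singer's Conjecture 0.2** *For a closed aspherical $n$–manifold, $b_j^{(2)}=0$ unless $2j=n$.*

**Conjecture 0.3** (Davis–Okun) *For a discrete group with a proper action on a contractible $n$–manifold, $b_j^{(2)}=0$ when $2j>n$.*

For negatively curved manifolds, Hopf's original form of 0.1 asks for a strict inequality.

Davis and Okun proved 0.2 for the manifolds of dimension at most $4$ which come from right-angled Coxeter groups. The recent preprint [O] proves it for all aspherical $4$–manifolds. Choi [Ch] proves it in all dimensions when the fundamental group virtually embeds in a right-angled Artin group.

The classical results in negative curvature use more than the group. They need a locally symmetric metric [Bor], a Kähler metric [G1], or a Riemannian metric which is sufficiently pinched at every point [DX], [JX].

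Here we replace pointwise pinching by a bound on one quasi-isometry invariant of the group. This is the Ahlfors regular conformal dimension of its boundary, written $\operatorname{Cdim}(G)$ and recalled in 2.1. No smooth structure, cubulation or finite cover is used. The first result holds for all nonelementary hyperbolic groups (Theorem 4.1.1 and Corollary 4.2.1).

**Theorem** *Let $j\ge2$ and $1<p<\infty$. If $p>\operatorname{Cdim}(G)/(j-1)$, then the unreduced $\ell^p$–cohomology of $G$ vanishes in degree $j$. In particular,*
$$b_j^{(2)}(G)\neq0\quad\Longrightarrow\quad \operatorname{Cdim}(G)\ge 2(j-1).$$

The fundamental group of a closed real hyperbolic $n$–manifold has $\operatorname{Cdim}=n-1$, the least possible value in dimension $n$. The main result says that the conjectures hold as long as this minimum is exceeded by less than $1$ (Theorem 5.3.1).

**Theorem** *Let $M$ be a closed aspherical topological manifold of dimension $n=2k$. Suppose that $G=\pi_1(M)$ is word hyperbolic and that $\operatorname{Cdim}(G)<n$. Then the $\ell^2$–Laplacian is invertible in every degree other than $k$, and*
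$$(-1)^k\chi(M)=b_k^{(2)}(G)>0.$$
*If $M$ is oriented and $k$ is even, then $\chi(M)>|\sigma(M)|$.*

This comes from the case $p=2$ of a statement which holds in every dimension: if $\operatorname{Cdim}(G)<n$ and $0<j<n$, then the $\ell^{n/j}$–cohomology of $G$ is nonzero in degree $j$ and in no other degree (Theorem 5.2.1).

Section 6 gives applications in which conformal dimension is not mentioned.

**Theorem** *Singer's Conjecture holds for a closed aspherical manifold $M$ of even dimension $n$ in each of the following cases.*

1. *$M$ has a locally CAT$(-1)$ metric of entropy at most $n$.*
2. *$\pi_1(M)$ embeds quasi-isometrically in $\mathbb H^{n+1}$.*

**Theorem** *Conjecture 0.3 holds for every convex cocompact group of isometries of a rank one symmetric space of noncompact type.*

These are partial results. The bound on conformal dimension is a real restriction, and we do not settle Hopf's conjecture for all negatively curved manifolds. In odd dimensions the method leaves the two middle $\ell^2$–Betti numbers undecided.

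The proof is a discrete version of a familiar Riemannian argument. Flowing along geodesics for time $t$ shrinks $j$–dimensional volume by a factor $e^{-(j-1)t}$. This contraction underlies Pansu's vanishing theorems for the $L^p$–cohomology of pinched manifolds [P] and Kapovich's bound on homological dimension [K]. We imitate the flow with Lipschitz partitions of unity on the boundary, inside the hyperbolic filling of Bourdon and Pajot [BP].

The link between conformal dimension and $\ell^p$–cohomology goes back to Pansu and to Gromov [G2, Section 8], and the exponent $Q/(j-1)$ is the one their work suggests. López Neumann [LN] compares conformal dimension with top degree $\ell^p$–cohomology for buildings. The nonzero classes in Section 5 are products of classes of degree one. This idea is also not ours; see [G2] and [E].

## 1 $\ell^p$–homology

### 1.1 Chains

Throughout, $G$ is a nonelementary word hyperbolic group and $X$ is the barycentric subdivision of a contractible Rips complex of $G$. The action on $X$ is proper and cocompact. The vertices of each simplex are ordered in a $G$–invariant way. We give the vertex set $X^0$ the edge path metric.

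Let $C_j(X)$ be the space of finite real $j$–chains. Its $\ell^p$–completion is written $\ell^pC_j(X)$, or $\ell^pC^j(X)$ when its elements are regarded as cochains. The operators $\partial$ and $\delta$ are bounded. We write $\ell^pH_j(X)$ and $\ell^pH^j(X)$ for the *unreduced* groups. The letters $p,q\in(1,\infty)$ always denote conjugate exponents.

**1.1.1** The number $b_j^{(2)}(G)$ is the von Neumann dimension of the space of $\ell^2$–cycles modulo the closure of the $\ell^2$–boundaries. It vanishes exactly when this quotient does.

**1.1.2** Suppose $\ell^2H_j(X)=\ell^2H^j(X)=0$. Then $\ell^2C_j(X)$ is the orthogonal sum of the images of $\partial$ and $\delta$, and both images are closed. Hence the Laplacian $\Delta_j=\partial\delta+\delta\partial$ is invertible.

### 1.2 Controlled maps

A linear map $S\colon C_i(X)\to C_j(X)$ is *controlled* if there is a constant $r$ with the following property. For every simplex $\sigma$, the chain $S\sigma$ is supported within distance $r$ of $\sigma$ and $\|S\sigma\|_1\le r$. We do not ask that $S$ be equivariant.

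The rows and columns of the matrix of a controlled map have uniformly bounded $\ell^1$–norms. So the map is bounded on every $\ell^p$.

**Lemma 1.2.1** *Let $T\colon C_*(X)\to C_*(X)$ be a controlled chain map which preserves the augmentation. Then $1-T=\partial h+h\partial$ for some controlled $h$.*

**Proof** The complex $X$ is acyclic, and there are finitely many orbits of balls of any given radius. So for each $r$ there is an $r'$ such that every reduced cycle $c$ in a ball of radius $r$ bounds a chain of norm at most $r'\|c\|_1$ in the concentric ball of radius $r'$. By induction on dimension, define $h\sigma$ to be such a filling of the cycle $\sigma-T\sigma-h\partial\sigma$. ∎

### 1.3 The full simplex

Put $\Lambda_j=\bigwedge^{j+1}C_0(X)$. Then $\Lambda_*$ is the oriented chain complex of the full simplex on $X^0$. If $\mu_0,\dots,\mu_j$ are finitely supported probability measures on $X^0$, then
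$$\partial(\mu_0\wedge\dots\wedge\mu_j)=\sum_i(-1)^i\,\mu_0\wedge\dots\wedge\widehat{\mu_i}\wedge\dots\wedge\mu_j. \tag{1.3.1}$$
For arbitrary $0$–chains $\nu_i$ we have
$$\|\nu_0\wedge\dots\wedge\nu_j\|_1\le\|\nu_0\|_1\cdots\|\nu_j\|_1. \tag{1.3.2}$$

**1.3.3** Stabilizers are finite, so each $\Lambda_j$ is a projective $\mathbb RG$–module. Since $X$ is acyclic, there is an equivariant chain map $\rho\colon\Lambda_*\to C_*(X)$ which preserves the augmentation. Fix one.

For each $D$ there are finitely many orbits of subsets of $X^0$ of diameter at most $D$. Hence there is a $D'$ with the following property. If $c\in\Lambda_j$ is supported on such a subset, then $\|\rho c\|_1\le D'\|c\|_1$, and $\rho c$ is supported within distance $D'$ of that subset.

## 2 The conformal gauge

### 2.1 Exponents and conformal dimension

Let $Z=\partial G$. The *conformal gauge* of $G$ is the set of metrics on $Z$ which are quasisymmetrically equivalent to a visual metric.

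Let $Q>0$. A metric is *$Q$–homogeneous* if there is a constant $C$ such that, for all $0<r\le r'$, an $r$–separated subset of a ball of radius $r'$ has at most $C(r'/r)^Q$ points. Every subspace of an Ahlfors $Q$–regular space is $Q$–homogeneous.

**2.1.1** We call $Q$ an *exponent for $G$* if the conformal gauge contains a $Q$–homogeneous metric. The infimum of the exponents is $\operatorname{Cdim}(G)$. Since $Z$ is uniformly perfect, this is the usual Ahlfors regular conformal dimension; see [MT]. Every number greater than $\operatorname{Cdim}(G)$ is an exponent.

For the rest of this section and in Section 3, fix an exponent $Q$. Fix also a $Q$–homogeneous metric $d$ in the gauge, scaled so that $Z$ has diameter less than $1$.

### 2.2 The hyperbolic filling

For $m\ge0$, choose a maximal $2^{-m}$–separated set $V_m\subset Z$. Thus $V_0$ is a single point. Let $V$ be the graph whose vertices are the pairs $(v,m)$ with $v\in V_m$. Two distinct vertices $(v,m)$ and $(w,m')$ are adjacent when
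$$|m-m'|\le1\quad\text{and}\quad d(v,w)\le 2^{2-m}+2^{2-m'}.$$
By homogeneity, $V$ has bounded valence.

**2.2.1** For $m>0$, each $(v,m)$ is adjacent to some $(w,m-1)$ with $d(v,w)\le 2^{1-m}$. By following such edges one obtains the following fact. A family of pairs of vertices $(v,m),(w,m')$ lies at bounded distance in $V$ if and only if $|m-m'|$ and $2^md(v,w)$ are both bounded on the family.

**2.2.2** We use the following standard theorem; see [BP, Section 2] and [BS]. *The graph $V$ is hyperbolic, its boundary is $Z$, and there is a quasi-isometry $X^0\to V$ which induces the identity on $Z$.*

Write this quasi-isometry as $x\mapsto(z(x),l(x))$, and let $s\colon V\to X^0$ be a quasi-inverse. Both graphs have bounded valence, so both maps have fibers of bounded size.

By 2.2.1, there is an integer $L\ge1$ such that any two vertices $x,y$ of a simplex of $X$ satisfy
$$|l(x)-l(y)|\le L,\qquad d(z(x),z(y))\le L\,2^{-l(x)}. \tag{2.2.3}$$

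**2.2.4** (*Levels*) The *level* of a vertex $x$ is $m(x)=L\lfloor l(x)/L\rfloor$. By (2.2.3), *the vertices of a simplex have at most two distinct levels*. This rounding is what produces the factor $j-1$ in our estimates.

### 2.3 Partitions of unity

For $v\in V_m$, put
$$\psi_{m,v}(z)=\max\{0,\,2-2^md(z,v)\},\qquad \varphi_{m,v}=\psi_{m,v}\Big/\sum_{w\in V_m}\psi_{m,w}.$$
The denominator is at least $1$. At each point it has a uniformly bounded number of nonzero terms. So the $\varphi_{m,v}$ form a partition of unity, $\varphi_{m,v}$ vanishes outside $B(v,2^{1-m})$, and
$$\sum_{v\in V_m}|\varphi_{m,v}(z)-\varphi_{m,v}(z')|\le C\,2^m\,d(z,z'). \tag{2.3.1}$$

## 3 A contracting chain map

In this section $R$ is a positive integer, and $C$ denotes constants which do not depend on $R$.

### 3.1 Definition of $T_R$

For $x\in X^0$, set $m_R(x)=\max\{m(x)-R,\,0\}$. Define a probability measure on $X^0$ by
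$$\mu_R(x)=\sum_{v\in V_{m_R(x)}}\varphi_{m_R(x),v}\bigl(z(x)\bigr)\cdot s\bigl(v,m_R(x)\bigr).$$
One may think of it as the result of moving $x$ about $R$ steps toward the root of $V$. For a simplex $\sigma=[x_0,\dots,x_j]$ of $X$, put
$$T_R\sigma=\rho\bigl(\mu_R(x_0)\wedge\dots\wedge\mu_R(x_j)\bigr).$$
By (1.3.1), $T_R$ is a chain map which preserves the augmentation.

**Lemma 3.1.1** *Let $x,y$ be vertices of a simplex $\sigma$.*

1. *The supports of the measures $\mu_R$ at the vertices of $\sigma$ lie in one set of diameter at most $C$.*
2. *The support of $\mu_R(x)$ lies within distance $CR$ of $x$.*
3. *If $m(x)=m(y)$, then $\|\mu_R(x)-\mu_R(y)\|_1\le C2^{-R}$.*

**Proof** Suppose $(v,m_R(x))$ contributes to $\mu_R(x)$ and $(w,m_R(y))$ contributes to $\mu_R(y)$. We have $|m_R(x)-m_R(y)|\le L$ and $m_R(x)\le l(x)$. So, by (2.2.3),
$$d(v,w)\le 2^{1-m_R(x)}+L2^{-l(x)}+2^{1-m_R(y)}\le C2^{-m_R(x)}.$$
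Now (1) follows from 2.2.1, since $s$ is a quasi-isometry.

For (2), start at $(z(x),l(x))$ and follow the edges of 2.2.1. After at most $R+L$ steps we reach a vertex $(v',m_R(x))$ with $d(v',z(x))\le2^{1-m_R(x)}$. This vertex is equal or adjacent to $(v,m_R(x))$.

For (3), let $m$ be the common level. If $m\le R$, the two measures are equal, because $V_0$ is a point. Otherwise (2.3.1) and (2.2.3) bound their difference by $C2^{m-R}\cdot L2^{-l(x)}$. This is at most $CL2^{-R}$, since $m\le l(x)$. ∎

**3.1.2** By parts (1) and (2) and by 1.3.3, each $T_R$ is controlled. So Lemma 1.2.1 gives a controlled map $h_R$ with
$$1-T_R=\partial h_R+h_R\partial .$$
We shall not need to estimate $h_R$ in terms of $R$.

### 3.2 The norm of $T_R$

**Lemma 3.2.1** *If $\sigma$ is a $j$–simplex and $j\ge1$, then $\|T_R\sigma\|_1\le C2^{-(j-1)R}$.*

**Proof** Sort the vertices of $\sigma$ by level. By 2.2.4 there are at most two classes. In each class, choose one vertex and subtract its measure from the measures of the other vertices in that class. This does not change the wedge product.

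Of the $j+1$ factors, at least $j-1$ now have norm at most $C2^{-R}$, by Lemma 3.1.1(3). Every factor has norm at most $2$. The claim follows from (1.3.2), Lemma 3.1.1(1) and 1.3.3. ∎

**Lemma 3.2.2** *A given simplex $\tau$ occurs in $T_R\sigma$ for at most $C2^{QR}$ simplices $\sigma$.*

**Proof** Suppose $\tau$ occurs in $T_R\sigma$. Let $x$ be a vertex of $\sigma$, and let $(v,m)$ contribute to $\mu_R(x)$. By Lemma 3.1.1(1) and 1.3.3, the vertex $s(v,m)$ lies within distance $C$ of $\tau$. So there are at most $C$ possibilities for $(v,m)$.

Fix one of them. Then $m\le l(x)\le m+R+L$, and $z(x)$ is a point of $V_{l(x)}$ in the ball $B(v,2^{1-m})$. By homogeneity, the number of possibilities for $(z(x),l(x))$ is at most
$$\sum_{i=0}^{R+L}C\,2^{Q(i+1)}\le C2^{QR}.$$
Each such pair comes from a bounded number of vertices $x$, and each vertex lies in a bounded number of simplices. ∎

**Proposition 3.2.3** *For $j\ge1$, the norm of $T_R$ on $\ell^qC_j(X)$ is at most*
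$$C\,2^{R\left(Q/p-(j-1)\right)}.$$
*The same bound holds for its transpose $T_R^*$ on $\ell^pC^j(X)$.*

**Proof** By Lemma 3.2.1, the columns of the matrix of $T_R$ have $\ell^1$–norm at most $A=C2^{-(j-1)R}$. In particular, every entry has absolute value at most $A$. By Lemma 3.2.2, the rows therefore have $\ell^1$–norm at most $B=C2^{QR}A$. Schur's test bounds the norm on $\ell^q$ by $A^{1/q}B^{1/p}$. ∎

## 4 The vanishing theorem

### 4.1 Vanishing above the critical exponent

**Theorem 4.1.1** *Let $j\ge2$ and $p>\operatorname{Cdim}(G)/(j-1)$. Then*
$$\ell^pH^j(X)=0\quad\text{and}\quad \ell^qH_j(X)=0.$$

**Proof** Choose an exponent $Q<p(j-1)$. By Proposition 3.2.3, we can fix $R$ so that $T=T_R$ has norm less than $1$ on $\ell^qC_j(X)$.

Let $c$ be an $\ell^q$–cycle of degree $j$. The series $w=\sum_{i\ge0}T^ic$ converges. Its sum is a cycle, because $T$ is a chain map. Hence, by 3.1.2,
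$$c=(1-T)w=\partial(h_Rw).$$
The same argument, applied to $T^*$ and $h_R^*$, shows that every $\ell^p$–cocycle of degree $j$ is a coboundary. ∎

### 4.2 The case $p=2$

Theorem 4.1.1 and 1.1.2 give the following.

**Corollary 4.2.1** *If $j\ge2$ and $\operatorname{Cdim}(G)<2(j-1)$, then $\Delta_j$ is invertible. In particular, $b_j^{(2)}(G)=0$.*

The Betti number still vanishes at the critical value, provided that this value is an exponent. Several applications need this borderline case.

**Theorem 4.2.2** *If $j\ge2$ and $2(j-1)$ is an exponent for $G$, then $b_j^{(2)}(G)=0$.*

**Proof** Take $Q=2(j-1)$. By Proposition 3.2.3, the operators $T_R$ are uniformly bounded on $\ell^2C_j(X)$.

Fix a $j$–simplex $\sigma$. Once $R$ exceeds the levels of its vertices, all the measures in the definition of $T_R\sigma$ coincide, and so $T_R\sigma=0$. Since finite chains are dense, $T_Rc\to0$ for every $c\in\ell^2C_j(X)$.

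If $c$ is a cycle, then $c-T_Rc=\partial(h_Rc)$. Thus $c$ is a limit of $\ell^2$–boundaries, and 1.1.1 applies. ∎

### 4.3 Examples

**4.3.1** (*Real hyperbolic space*) A cocompact lattice in $\operatorname{Isom}(\mathbb H^{2j-1})$ has $\operatorname{Cdim}=2(j-1)$, and $\Delta_j$ is not invertible [DX]. So the bound in Corollary 4.2.1 cannot be improved for any $j$.

**4.3.2** (*Right-angled buildings*) Let $G$ be the graph product of cyclic groups of order $t\ge3$ over an $r$–gon, where $r\ge5$. Bourdon [Bo2] proved that
$$\operatorname{Cdim}(G)=1+\frac{\log(t-1)}{\operatorname{arccosh}\bigl((r-2)/2\bigr)}.$$
The Euler characteristic of $G$ is $1-r(t-1)/t^2$. It is positive exactly when $(t-1)+(t-1)^{-1}>r-2$, that is, exactly when $\operatorname{Cdim}(G)>2$.

Take $t=r-1$ and let $r\to\infty$. This gives groups with $b_2^{(2)}>0$ whose conformal dimension tends to $2$. So for $j=2$ the bound is also optimal for Betti numbers.

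## 5 Poincaré duality groups

### 5.1 Duality and the boundary

In 5.1 and 5.2, suppose that $G$ is a torsion-free, orientable Poincaré duality group of dimension $n\ge2$ over $\mathbb Z$. Its fundamental class lifts to a $G$–invariant, locally finite cycle $[X]=\sum c_\sigma\sigma$. The coefficients $c_\sigma$ are bounded.

**5.1.1** Cap product with $[X]$ is an equivariant chain homotopy equivalence from finitely supported cochains to finite chains. Equivariant maps between these complexes are controlled. Hence
$$\ell^pH^i(X)\cong\ell^pH_{n-i}(X)\quad\text{and}\quad b_i^{(2)}(G)=b^{(2)}_{n-i}(G).$$

**5.1.2** By Bestvina and Mess [BM], the compactification $X\cup Z$ is contractible and $\dim Z=n-1$. The connecting homomorphism
$$\check H^{n-1}(Z;\mathbb Z)\to H^n_c(X;\mathbb Z)$$
is therefore an isomorphism. Evaluation on $[X]$ identifies the group on the right with $\mathbb Z$.

### 5.2 Concentration in one degree

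**Theorem 5.2.1** *Suppose $\operatorname{Cdim}(G)<n$. Let $0<j<n$ and $p=n/j$. Then $\ell^pH^i(X)=0$ for all $i\ne j$, and the reduced $\ell^p$–cohomology is nonzero in degree $j$.*

**Proof of the vanishing** If $i\ge j+1$, then $p(i-1)\ge n$, so Theorem 4.1.1 applies.

Suppose $i\le j-1$. The conjugate exponent is $q=n/(n-j)$, and $q(n-i-1)\ge n$. Apply Theorem 4.1.1 with $p$ and $q$ interchanged. This gives $\ell^pH_{n-i}(X)=0$, and 5.1.1 finishes the argument. ∎

**5.2.2** For the nonvanishing, choose an exponent $Q<n$ and use the notation of Section 2.

Since $\dim Z=n-1$, Hopf's theorem gives a map $f\colon Z\to\mathbb S^{n-1}$ which pulls the fundamental cohomology class back to a generator of $\check H^{n-1}(Z;\mathbb Z)$. We may take $f$ to be Lipschitz for $d$. To do so, approximate it by a Lipschitz map into $\mathbb R^n$ and project radially.

Define $F=(F_1,\dots,F_n)\colon X\to\mathbb R^n$ by $F(x)=f(z(x))$ on vertices, and extend affinely over simplices. The image lies in the closed unit ball $\mathbb B^n$. By 2.2.2, $F$ and $f$ together form a continuous map on $X\cup Z$.

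Put $u_i=\delta F_i$. By (2.2.3), $|u_i|\le C2^{-l(x)}$ on every edge at $x$. At most $C2^{Qm}$ vertices have $l(x)=m$. Since $Q<n$, it follows that
$$u_1,\dots,u_n\in\ell^nC^1(X).$$
By Hölder's inequality, a cup product of $r\le n$ of these cocycles lies in $\ell^{n/r}$. So we may define
$$I(i_1,\dots,i_n)=\bigl\langle u_{i_1}\cup\dots\cup u_{i_n},[X]\bigr\rangle .$$

**Lemma 5.2.3** *The function $I$ is alternating, and $I(1,\dots,n)=\pm\operatorname{vol}(\mathbb B^n)$.*

**Proof** For $1$–cocycles $u,v$, let $uv$ denote their pointwise product on ordered edges. Evaluating on a triangle gives
$$u\cup v+v\cup u=-\delta(uv).$$
So, if two $n$–fold products of the $u_i$ differ by a transposition of neighboring factors, their sum is the coboundary of an $\ell^1$–cochain. Such a coboundary vanishes on the bounded cycle $[X]$. Thus $I$ is alternating.

On a simplex $\sigma=[x_0,\dots,x_n]$, the cochain
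$$\sum_\pi\operatorname{sgn}(\pi)\,u_{\pi(1)}\cup\dots\cup u_{\pi(n)}$$
takes the value $\det\bigl(F(x_1)-F(x_0),\dots,F(x_n)-F(x_{n-1})\bigr)$. This is $n!$ times the signed volume of $F(\sigma)$. Therefore
$$I(1,\dots,n)=\sum_\sigma c_\sigma\cdot\bigl(\text{signed volume of }F(\sigma)\bigr)=\int_{\mathbb B^n}\deg(y)\,dy .$$
Here $\deg(y)$ counts the simplices whose image contains $y$, each with weight $c_\sigma$ and with the sign of $F|_\sigma$. The sum converges absolutely, which justifies the interchange with the integral.

Let $y$ be an interior point of the ball which is not in the image of any $(n-1)$–simplex. Then $F^{-1}(y)$ is compact, and $\deg(y)$ is the value on $[X]$ of the pullback of the generator of $H^n(\mathbb B^n,\mathbb B^n-y)$. By naturality, this pullback is, up to sign, the image under the connecting homomorphism of the generator chosen in 5.2.2. So $\deg(y)=\pm1$ by 5.1.2, with a sign independent of $y$. ∎

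**5.2.4** (*Proof of the nonvanishing in Theorem 5.2.1*) Put
$$a=u_1\cup\dots\cup u_j\in\ell^pC^j(X),\qquad b=u_{j+1}\cup\dots\cup u_n\in\ell^qC^{n-j}(X).$$
The functional $a'\mapsto\langle a'\cup b,[X]\rangle$ is continuous on $\ell^pC^j(X)$. It vanishes on $\ell^p$–coboundaries, since $\delta e\cup b=\delta(e\cup b)$ and $e\cup b\in\ell^1$. By Lemma 5.2.3 it does not vanish on the cocycle $a$. Hence $a$ is not a limit of coboundaries. ∎

### 5.3 The conjectures of Singer and Hopf

**Theorem 5.3.1** *Let $M$ be a closed aspherical topological manifold of dimension $n=2k$. Suppose that $G=\pi_1(M)$ is hyperbolic and that $\operatorname{Cdim}(G)<n$. Then:*

1. *$\Delta_i$ is invertible for all $i\ne k$;*
2. *$(-1)^k\chi(M)=b_k^{(2)}(G)>0$;*
3. *if $M$ is oriented and $k$ is even, then $\chi(M)>|\sigma(M)|$.*

**Proof** Passing to a double cover, we may assume that $M$ is oriented. Apply Theorem 5.2.1 with $j=k$, so that $p=2$. Together with 1.1.2 and Atiyah's formula, this gives (1) and (2).

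Now let $k$ be even. The form $\langle\,\cdot\cup\cdot\,,[X]\rangle$ on reduced $\ell^2$–cohomology in degree $k$ is symmetric, nonsingular and $G$–invariant. It splits this Hilbert module into a positive part $\mathcal H^+$ and a negative part $\mathcal H^-$. The $L^2$–signature theorem states that
$$\sigma(M)=\dim_G\mathcal H^+-\dim_G\mathcal H^-.$$
It is due to Atiyah [A] for smooth manifolds and to Lück and Schick [LS] for topological manifolds.

The class $a$ of 5.2.4 is nonzero. It is also isotropic, because $I$ is alternating. So neither $\mathcal H^+$ nor $\mathcal H^-$ is zero. Their dimensions add up to $\chi(M)$, and (3) follows. ∎

**5.3.2** (*The borderline case*) If we assume only that $n=2k$ is an exponent for $G$, then Singer's Conjecture still holds for $M$. Indeed, Theorem 4.2.2 gives $b_i^{(2)}(G)=0$ for $i\ge k+1$, and 5.1.1 gives the rest.

**5.3.3** (*Odd dimensions*) Suppose $n=2k+1$ and $\operatorname{Cdim}(G)<n+1$. Corollary 4.2.1 and duality show that $\Delta_i$ is invertible for $i\ne k,k+1$. By 4.3.1, one cannot expect invertibility in these two degrees.

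## 6 Some consequences

### 6.1 Actions on CAT$(-1)$ spaces

Suppose $G$ acts properly and isometrically on a proper CAT$(-1)$ space $Y$. The *critical exponent* of the action is
$$\delta=\limsup_{r\to\infty}\frac1r\log\#\{g\in G\mid d_Y(y,gy)\le r\}.$$
Assume that the action is *convex cocompact*, that is, that its orbits are quasiconvex.

The boundary of $Y$ carries a metric $e^{-(\xi|\eta)_y}$, where $(\xi|\eta)_y$ is the Gromov product [Bo1]. The restriction of this metric to the limit set lies in the conformal gauge of $G$. By Coornaert [Coo], the restriction is Ahlfors $\delta$–regular. So $\delta$ is an exponent for $G$, and Theorem 4.2.2 gives the following.

**Theorem 6.1.1** *If $j\ge2$ and $b_j^{(2)}(G)\ne0$, then every convex cocompact action of $G$ on a proper CAT$(-1)$ space has $\delta>2(j-1)$.*

The *entropy* of a closed, locally CAT$(-1)$ manifold is the critical exponent of the action on its universal cover. From Theorem 5.3.1 and 5.3.2 we obtain the next result.

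**Theorem 6.1.2** *Let $M^{2k}$ be a closed topological manifold with a locally CAT$(-1)$ metric of entropy $h\le2k$. Then Singer's Conjecture holds for $M$, and so $(-1)^k\chi(M)\ge0$. If $h<2k$, then all the conclusions of Theorem 5.3.1 hold.*

**6.1.3** The theorem applies to piecewise hyperbolic metrics as well as to smooth ones.

For a Riemannian $n$–manifold with sectional curvature at most $-1$, one always has $h\ge n-1$. By Bishop's inequality, $h\le n$ whenever $\operatorname{Ric}\ge -n^2/(n-1)$. In particular, this holds when the sectional curvature lies in $[-n^2/(n-1)^2,\,-1]$. This recovers a pinching theorem of the kind proved in [DX] and [JX]. Theorem 6.1.2 itself assumes no lower curvature bound.

### 6.2 Symmetric spaces of rank one

**Theorem 6.2.1** *Let $Y$ be a rank one symmetric space of noncompact type and of real dimension $n$. Let $G$ be a convex cocompact group of isometries of $Y$. Then*
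$$b_j^{(2)}(G)=0\quad\text{for all }j>n/2.$$

**Proof** For elementary groups this is clear. For cocompact lattices it follows from Borel's theorem [Bor] that $Y$ has no nonzero $L^2$ harmonic forms outside degree $n/2$. So suppose $G$ is neither.

Scale $Y$ so that the maximum of its sectional curvature is $-1$. The critical exponent $\delta$ is at most the volume entropy of $Y$.

In the real case, $\delta\le n-1$. If $j>n/2$, then $2(j-1)\ge n-1$, so Theorem 6.1.1 applies.

In the other cases $n$ is even, so $j>n/2$ means $2(j-1)\ge n$. It is enough to show that $\delta\le n$. In the complex case, the volume entropy of $Y$ equals $n$.

In the quaternionic and octonionic cases the volume entropy exceeds $n$, and we use Corlette's gap theorem [Cor]. It says that a convex cocompact group which is not a lattice has $\delta\le4m$ in quaternionic hyperbolic $m$–space ($m\ge2$), and $\delta\le16$ in the octonionic hyperbolic plane. In both cases this bound is exactly $n$. ∎

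### 6.3 Quasi-isometric embeddings

The hypotheses of Sections 4 and 5 are quasi-isometry invariant, so an action on the ambient space is not needed.

**Theorem 6.3.1**

1. *Suppose a finitely generated group $G$ embeds quasi-isometrically in a real or complex hyperbolic space of real dimension $n\ge2$. Then $b_j^{(2)}(G)=0$ for $j>n/2$.*
2. *Let $M$ be a closed aspherical manifold of even dimension $n$. If $\pi_1(M)$ embeds quasi-isometrically in $\mathbb H^{n+1}$, then all the conclusions of Theorem 5.3.1 hold for $M$.*

**Proof** In both cases the group is hyperbolic, and we may assume that it is nonelementary. The embedding induces a quasisymmetric embedding of boundaries [BS].

The boundary of the target is Ahlfors regular. In (1) its dimension is $n-1$ in the real case and $n$ in the complex case. This number is therefore an exponent for $G$, and (1) follows from Theorem 4.2.2.

For (2), let $\Lambda\subset\mathbb S^n$ be the image of $\partial G$. Recall that $\Lambda$ is *porous* if, for some $c>0$, every ball of radius $r\le1$ in $\mathbb S^n$ contains a ball of radius $cr$ which misses $\Lambda$. A porous subset of $\mathbb S^n$ is $Q$–homogeneous for some $Q<n$ [Lu]. So it is enough to show that $\Lambda$ is porous.

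Suppose it is not. Composing the embedding with suitable isometries of $\mathbb H^{n+1}$, we get embeddings $\phi_i$ whose limit sets converge to all of $\mathbb S^n$ in the Hausdorff metric. They all have the same quasi-isometry constants.

By the Morse lemma, there is a constant $D$ such that every geodesic with both ends in the limit set of $\phi_i$ lies within distance $D$ of $\phi_i(G)$. Hence each point of $\mathbb H^{n+1}$ lies within distance $D+1$ of $\phi_i(G)$ for all large $i$.

After precomposing with left translations, we may assume that the points $\phi_i(1)$ stay bounded. A subsequence then converges pointwise to a quasi-isometry $G\to\mathbb H^{n+1}$. This gives $\partial G\cong\mathbb S^n$, which contradicts 5.1.2. ∎
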